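\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{prob}{Problem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\Ext}{{\textstyle\bigwedge}}

\title[The sharp Robert--Sargos inequality]{The sharp Robert--Sargos inequality,\\ and rational points near curved surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Diophantine inequalities, rational points near manifolds, Margulis functions}
\subjclass[2020]{11D75, 11J25, 11L07, 37A17}

\begin{document}

\begin{abstract}
Robert and Sargos proved that the inequality $|n_1^\alpha+n_2^\alpha-n_3^\alpha-n_4^\alpha|\le \delta N^\alpha$ has $O(N^{2+\e}+\delta N^{4+\e})$ solutions in integers $N<n_i\le 2N$. We show that the exact order of the number of solutions is $N^2+\delta N^4$ for every real $\alpha$ other than $0,1,2$. For these three exponents the statement is false. The result follows from a bound with no logarithmic loss for the number of rational points near a curved analytic surface in $\R^3$ that is nowhere ruled. The proof compares the lattices attached to the surface with a random walk indexed by a tree, and shows that the excursions of this walk caused by rational lines are short-lived.
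\end{abstract}

\maketitle

\section{Introduction}

For a real number $\alpha$, an integer $N\ge1$ and $0\le\delta\le1$, let $E_\alpha(N,\delta)$ be the number of integer solutions of
\begin{equation}\label{eq:ineq}
|n_1^\alpha+n_2^\alpha-n_3^\alpha-n_4^\alpha|\le\delta N^\alpha,\qquad N<n_1,n_2,n_3,n_4\le 2N .
\end{equation}
This quantity controls the fourth moment of exponential sums with monomial phase. Through the double large sieve it enters many estimates of analytic number theory.

There are at least $N^2$ diagonal solutions. Moreover, the $N^2$ sums $n_1^\alpha+n_2^\alpha$ lie in an interval of length $O(N^\alpha)$, so the Cauchy--Schwarz inequality produces $\gg\delta N^4$ solutions. Hence
\begin{equation}\label{eq:lower}
E_\alpha(N,\delta)\gg_\alpha N^2+\delta N^4 .
\end{equation}
Robert and Sargos \cite{RS} proved that this is the truth up to a factor $N^\e$ when $\alpha\neq0,1$. Some extra factor is needed for $\alpha=2$, where the number of exact solutions has order $N^2\log N$. This leaves the following question.

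\begin{prob}
For which exponents $\alpha$ is \eqref{eq:lower} the exact order of magnitude?
\end{prob}

We show that the only exceptions are $0$, $1$ and $2$. The reason is geometric. For $\alpha=2$ the surface behind \eqref{eq:ineq} is covered by lines, and for $\alpha\ne0,1,2$ it is not.

\subsection{Rational points near a surface}
Let $U\subset\R^2$ be open, let $f:U\to\R$ be smooth, and let $K\subset U$ be compact. For $Q\ge2$ and $\delta\ge0$ put
$$
\mathcal N(Q,\delta)=\#\Big\{(q,n_1,n_2,n_3)\in\Z^4:\ 1\le q\le Q,\ \big(\tfrac{n_1}q,\tfrac{n_2}q\big)\in K,\ \big|qf\big(\tfrac{n_1}q,\tfrac{n_2}q\big)-n_3\big|\le\delta\Big\}.
$$
This counts the rational points of denominator $q\le Q$ at vertical distance at most $\delta/q$ from the graph of $f$. Volume considerations predict about $\delta Q^3$ such points. In addition, a single rational line on the graph can contribute $Q^2$ points. The inequality \eqref{eq:ineq} corresponds to $f(X,Y)=(X^\alpha+Y^\alpha-1)^{1/\alpha}$.

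We call the graph of $f$ \emph{nowhere ruled} if none of its nonempty relatively open subsets is a union of line segments of positive length.

\subsection{Main results}

\begin{thm}\label{thm:RS}
Let $\alpha\in\R\setminus\{0,1,2\}$. Then, for all $N\ge1$ and $0\le\delta\le1$,
$$
E_\alpha(N,\delta)\asymp_\alpha N^2+\delta N^4 .
$$
\end{thm}

\begin{thm}\label{thm:surface}
Suppose that $\det\operatorname{Hess}f\neq0$ on $U$. Then, for all $Q\ge2$ and $\delta\ge0$,
\begin{equation}\label{eq:withlog}
\mathcal N(Q,\delta)\ll_{f,K}\delta Q^3+Q^2\log Q .
\end{equation}
Suppose in addition that one of the following holds:
\begin{enumerate}
\item[(i)] $\det\operatorname{Hess}f>0$ on $U$;
\item[(ii)] $f$ is real analytic and its graph is nowhere ruled.
\end{enumerate}
Then
\begin{equation}\label{eq:nolog}
\mathcal N(Q,\delta)\ll_{f,K}\delta Q^3+Q^2 .
\end{equation}
\end{thm}

The logarithm in \eqref{eq:withlog} is needed for $f(X,Y)=XY$, where one counts solutions of $n_1n_2=qn_3$. Neither term in \eqref{eq:nolog} can be reduced in general, by \eqref{eq:lower}. We do not decide whether the logarithm can occur for a ruled surface that is not a quadric, and our method gives no asymptotic formula.

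Write $e(x)=e^{2\pi ix}$. If we majorize the indicator function of an interval by a Fej\'er kernel and expand the fourth power, Theorem \ref{thm:RS} gives the following mean value estimate.

\begin{cor}
Let $\alpha\notin\{0,1,2\}$ and $|a_n|\le1$. For every interval $I$ of length $X\ge1$,
$$
\frac1X\int_I\Big|\sum_{N<n\le2N}a_n\,e\big(x(n/N)^\alpha\big)\Big|^4dx\ll_\alpha N^2+\frac{N^4}X .
$$
\end{cor}

The argument is sketched in Section \ref{sec:outline}. Section \ref{sec:prelim} contains the estimates on lattices, and Section \ref{sec:proof} derives the two theorems from them.

\subsection{Relations to previous results}
The closest earlier result is that of Huang \cite{Huang}. For surfaces with nonvanishing curvature he proved
$$
\mathcal N(Q,\delta)\ll\delta Q^3+Q^2\exp\big(c\sqrt{\log Q}\big),
$$
along with an asymptotic formula for a weighted count and analogues in higher dimensions. Applied to \eqref{eq:ineq}, this replaces the bound of \cite{RS} by $\delta N^4+N^2\exp(c\sqrt{\log N})$. Both arguments iterate a duality that comes from Poisson summation, and the loss accumulates in the iteration. Neither distinguishes $\alpha=2$ from the other exponents. Huang's method was extended to other manifolds by Schindler and Yamagishi \cite{SY} and by Srivastava and Technau \cite{ST}.

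Attaching a lattice to each small piece of a manifold is a well established way to study nearby rational points; see Elkies \cite{Elkies}, Beresnevich \cite{Ber}, and Schindler, Srivastava and Technau \cite{SST}. Recently Smith \cite{Smith} used Ratner's theorems to obtain sharp \emph{lower} bounds very near hypersurfaces that are not rational quadrics.

Our starting point is the system of integral inequalities of Eskin, Margulis and Mozes \cite{EMM98}. We use it with a different exponent in each exterior power, as do Benoist and Quint \cite{BQ}. The logarithm in \eqref{eq:withlog} is the one found in \cite{EMM98} for quadratic forms of signature $(2,2)$. Its source, rational planes that are almost isotropic, was analysed in \cite{EMM05} under a Diophantine condition on the form. Here the osculating quadratic form varies from point to point, and no Diophantine condition is available. The new step is Proposition \ref{prop:rare}, which uses the cubic term of the surface in its place. The comparison of a small and a large sublevel set in that proof is modelled on the linearization technique of Dani and Margulis \cite{DM}.

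\subsection{Outline of the proof}\label{sec:outline}
The essential case is $\delta=1/Q$, with $Q=2^t$. Cut the surface into $4^t$ pieces of diameter about $2^{-t}$. The integer vectors counted over one piece lie in a box with sides about $2^t,1,1,2^{-t}$. Mapping this box to a cube turns $\Z^4$ into a unimodular lattice. We thus obtain one lattice for each vertex of the tree of dyadic squares. Up to an error $O(2^{-t})$, the lattice of a child is obtained from that of its parent by an element of an orthogonal group. A random branch of the tree therefore carries an approximate random walk on the space of lattices.

We must bound the mean number of lattice points in a fixed ball at generation $t$. This number is large only if the lattice has a sublattice of rank $1$, $2$ or $3$ with small covolume. The walk tends to enlarge covolumes in ranks $1$ and $3$. For convex surfaces it does so in rank $2$ as well, and case (i) follows.

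For saddle surfaces, rank $2$ is critical: the mean reciprocal covolume of a plane need not decrease along the walk (Lemma \ref{lem:neutral}). We classify planes of small covolume by the generation $s$ at which their current excursion began. Each $s\le t$ contributes $O(1)$, which gives \eqref{eq:withlog}.

An excursion can be long only if the corresponding line follows an asymptotic curve of the surface very closely at generation $s$. If the surface is nowhere ruled, its asymptotic curves bend. The line then follows the curve very closely on only a small part of the stretch where it follows the curve roughly. The total size of these stretches is bounded by the estimates already proved. As a result, generation $s$ contributes only $O(2^{-c\min(s,t-s)})$, and the sum over $s$ is bounded.

\section{Preliminaries}\label{sec:prelim}

Implied constants may depend on the surface and on its parametrization. We write $|\cdot|$ both for Euclidean norms, including those on exterior powers, and for Lebesgue measure. The following standard facts will be used.

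\begin{itemize}
\item[(F1)] Let $\Lambda\subset\R^4$ be a lattice. For a subspace $V$ spanned by vectors of $\Lambda$, let $d(V)$ be the covolume of $V\cap\Lambda$ in $V$, with $d(\{0\})=1$. Then $d(V)d(V')\ge d(V\cap V')\,d(V+V')$; see \cite[Lemma 5.6]{EMM98}.

\item[(F2)] If $\Lambda$ has successive minima $\lambda_1\le\dots\le\lambda_4$, then it has a basis $b_1,\dots,b_4$ with $|\sum x_ib_i|\asymp\sum|x_i|\lambda_i$ for all real $x_i$; see \cite{Cassels}.

\item[(F3)] Let $P$ be a polynomial of degree at most $d$ in one or two variables, with a coefficient of modulus at least $\mu$. Then $\{|P|\le\e\}$ meets a fixed box in measure $O_d((\e/\mu)^{1/d})$. If $g$ is a smooth real function with $|g^{(j)}|\ge c>0$ on an interval, then $\{|g|\le\e\}$ meets that interval in measure $O_{j,c}(\e^{1/j})$.

\item[(F4)] If $\beta$ is real analytic near $[0,1]^2$ and does not vanish identically there, then $|\{z\in[0,1]^2:|\beta(z)|\le\e\}|\ll\e^{c}$ for some $c>0$.
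\end{itemize}

\subsection{A tree of lattices}\label{sec:tree}
By compactness, it suffices to prove Theorem \ref{thm:surface} for one patch of the graph. We parametrize the patch by
$$
r(z)=\big(1,\,X(z),\,Y(z),\,f(X(z),Y(z))\big)\in\R^4,\qquad z=(x,y)\in\Omega=[0,1]^2,
$$
where $(X,Y)$ is a diffeomorphism defined near $\Omega$. Let $m(z)$ be the multiple of $(0,0,0,1)$ for which the matrix $F(z)$ with columns $r,r_x,r_y,m$ has determinant $1$. Let $H=H_z$ be the symmetric bilinear form on $\R^2$ whose entries are the $m$-components of $r_{xx},r_{xy},r_{yy}$ in this frame. It is nondegenerate by the hypothesis on $f$. We speak of the \emph{convex case} if $H$ is definite, and of the \emph{saddle case} otherwise.

In the saddle case the two null directions of $H$ form transverse smooth line fields. We take local first integrals of these fields as the coordinates $x,y$. They are analytic if $f$ is. In these \emph{asymptotic coordinates},
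\begin{equation}\label{eq:structure}
r_{xx}=\beta_0r_x+\beta r_y,\qquad r_{yy}=\gamma r_x+\gamma_0r_y,\qquad r_{xy}\in\omega m+\operatorname{span}(r_x,r_y),
\end{equation}
with smooth coefficients and $\omega\neq0$. If $\beta\equiv0$, the curves $y=\text{const}$ are line segments. If $\gamma\equiv0$, so are the curves $x=\text{const}$. Hence, by (F4), hypothesis (ii) implies that for some $c_1>0$
\begin{equation}\label{eq:sublevel}
|\{z\in\Omega:\min(|\beta(z)|,|\gamma(z)|)\le\e\}|\ll\e^{c_1}\qquad(\e>0).
\end{equation}
This is the only way in which (ii) will be used.

For an integer $t\ge0$ and $w\in\Ext^i\R^4$, put
$$
d_t=\operatorname{diag}(2^{-t},1,1,2^t),\qquad g_t(z)=d_tF(z)^{-1}\in SL_4(\R),\qquad \|w\|_{t,z}=|g_t(z)w| .
$$
A rational subspace of dimension $i$ is identified with the wedge product $w$ of a basis of its integer points. This vector is defined up to sign, and $\|w\|_{t,z}$ is the covolume of the corresponding sublattice of $g_t(z)\Z^4$. For $i=1,2,3$ define the \emph{heights}
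$$
A_i(t,z)=\max\big\{\|w\|_{t,z}^{-1}:\ w\text{ a rational subspace of dimension }i\big\}.
$$

Write $\R^4=\R e_0\oplus\R^2\oplus\R e_3$, where $\R^2$ has basis $e_1,e_2$. For $\zeta\in\R^2$ define $u(\zeta)=u_z(\zeta)\in SL_4(\R)$ by
\begin{equation}\label{eq:u}
u(\zeta)e_0=e_0-\zeta+\tfrac12H(\zeta,\zeta)e_3,\qquad u(\zeta)v=v-H(\zeta,v)e_3\ \ (v\in\R^2),\qquad u(\zeta)e_3=e_3 .
\end{equation}
Then $u(\zeta)^{-1}=u(-\zeta)$. Both $u(\zeta)$ and $d_t$ preserve the quadratic form $2v_0v_3-H(v,v)$ in the variable $v_0e_0+v+v_3e_3$.

\begin{lem}\label{lem:local}
If $z_0$ and $z=z_0+2^{-t}\zeta$ lie in $\Omega$ and $|\zeta|\le2$, then
$$
g_t(z)g_t(z_0)^{-1}=u_{z_0}(\zeta)+O(2^{-t}).
$$
\end{lem}

\begin{proof}
Put $h=2^{-t}\zeta$. By Taylor's formula, in blocks of sizes $1,2,1$,
$$
F(z_0)^{-1}F(z)=\begin{pmatrix}1&0&0\\ h+O(|h|^2)&I+O(|h|)&0\\ \frac12H(h,h)+O(|h|^3)&H(h,\cdot)+O(|h|^2)&1+O(|h|)\end{pmatrix}.
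$$
Conjugation by $d_t$ gives $g_t(z_0)g_t(z)^{-1}=u_{z_0}(-\zeta)+O(2^{-t})$. This matrix is bounded and has determinant $1$, so we may invert the relation.
\end{proof}

A \emph{square of generation $t$} is a dyadic subsquare of $\Omega$ of side $2^{-t}$. By Lemma \ref{lem:local} and the definition of $d_t$, for $z,z'$ in the same square of generation $t$ we have
\begin{equation}\label{eq:compare}
\|w\|_{t,z}\asymp\|w\|_{t,z'},\qquad \|w\|_{t+1,z}\asymp\|w\|_{t,z},\qquad |w|\ll2^t\|w\|_{t,z}.
\end{equation}
The first two relations pass to the heights.

\subsection{Moments of the heights}
Set $p_1=p_3=3/2$. Set $p_2=1$ in the convex case and $p_2=4/5$ in the saddle case.

\begin{lem}\label{lem:contract}
For $i=1,2,3$, uniformly in $z\in\Omega$ and in unit vectors $w\in\Ext^i\R^4$,
$$
\lim_{L\to\infty}\int_{[0,1]^2}|d_Lu_z(\zeta)w|^{-p_i}\,d\zeta=0 .
$$
\end{lem}

\begin{proof}
The invariant quadratic form identifies $\Ext^3\R^4$ with $\R^4$, equivariantly and with bounded distortion. So we may assume $i\le2$.

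The eigenvalues of $d_L$ on $\Ext^i\R^4$ are $2^{-L},1,2^L$. Let $w^-$, $P^0(\zeta)$ and $P^+(\zeta)$ be the corresponding components of $u(\zeta)w$. The first does not depend on $\zeta$, the second is affine in $\zeta$, and the third has degree at most $2$.

If $i=1$ and $w=v_0e_0+v+v_3e_3$, then $w^-=v_0e_0$ and
$$
P^0=v-v_0\zeta,\qquad P^+=\big(v_3-H(\zeta,v)+\tfrac12v_0H(\zeta,\zeta)\big)e_3 .
$$
If $i=2$ and $w=e_0\wedge v+a\,e_0\wedge e_3+b\,e_1\wedge e_2+v'\wedge e_3$, then $w^-=e_0\wedge v$ and
\begin{align*}
P^0&=\big(a-H(\zeta,v)\big)\,e_0\wedge e_3+\big(b-\det(\zeta,v)\big)\,e_1\wedge e_2,\\
P^+&=\big(v'-a\zeta+bJH\zeta+H(\zeta,v)\zeta-\tfrac12H(\zeta,\zeta)v\big)\wedge e_3 .
\end{align*}
Here $J$ is the rotation by $\pi/2$, and $H$ also denotes the matrix of the form.

We first note that $P^+$ vanishes identically only if $w=0$. This is clear for $i=1$. For $i=2$, the vanishing of the quadratic part gives $H(\zeta,\zeta)\det(\zeta,v)\equiv0$, so $v=0$. The vanishing of the linear part gives $a=b=0$, because $JH$ is nonzero and has trace zero. The constant part gives $v'=0$. By compactness, $P^+$ has a coefficient of modulus $\gg1$. By (F3), the set $Z=\{\zeta\in[0,1]^2:|P^+|\le2^{-L/2}\}$ has measure $O(2^{-L/4})$. Outside $Z$ the integrand is at most $2^{-Lp_i/2}$.

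On $Z$ we use $|d_Lu(\zeta)w|\gg G(\zeta)$, where $G=|P^0|+|P^+|$. Let $\rho=1$ if $i=2$ and we are in the saddle case, and let $\rho=2$ otherwise. Then $\rho>p_i$. We claim that
$$
|\{\zeta\in[0,1]^2:G(\zeta)\le\e\}|\ll\e^\rho .
$$
Since $|u(\zeta)w|\gg1$, we have $G\gg1$ if $|w^-|$ is below a small constant. Otherwise $|w^-|\gg1$, and the linear part of $P^0$ has at least $\rho$ singular values that are $\gg1$. Indeed, this is evident except when $i=2$ and $H$ is definite. In that case the map $\zeta\mapsto(H(\zeta,v),\det(\zeta,v))$ is bounded and has determinant $\pm H(v,v)$. The claim follows.

Thus $\int G^{-p}\ll1$ for some $p>p_i$. By H\"older's inequality the integral over $Z$ tends to zero uniformly.
\end{proof}

\begin{prop}\label{prop:moments}
Let $\Phi_t(z)=1+\sum_{i=1}^3A_i(t,z)^{p_i}$. Then $\sup_{t\ge0}\int_\Omega\Phi_t(z)\,dz<\infty$.
\end{prop}

\begin{proof}
Fix $\e>0$. Let $S=z_0+2^{-t}[0,1]^2$ be a square of generation $t$. By Lemma \ref{lem:local}, for $z=z_0+2^{-t}\zeta\in S$,
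$$
g_{t+L}(z)=\big(I+O(4^L2^{-t})\big)\,d_Lu_{z_0}(\zeta)\,g_t(z_0).
$$
By Lemma \ref{lem:contract} we can choose $L$, and then $t_0$, so that for all $t\ge t_0$ and all nonzero $w\in\Ext^i\R^4$
\begin{equation}\label{eq:drift}
\frac1{|S|}\int_S\|w\|_{t+L,z}^{-p_i}\,dz\le\e\,\|w\|_{t,z_0}^{-p_i}.
\end{equation}
There is also a constant $D=D(L)$ such that $\|w\|_{t+L,z}/\|w\|_{t,z_0}\in[D^{-1},D]$ for $z\in S$.

Fix $i$, and let the rational subspace $w$ attain $A_i(t,z_0)$. Suppose first that every other rational subspace $w'$ of dimension $i$ has $\|w'\|_{t,z_0}>D^2\|w\|_{t,z_0}$. Then $w$ attains $A_i(t+L,z)$ for all $z\in S$. By \eqref{eq:drift}, the mean of $A_i(t+L,\cdot)^{p_i}$ over $S$ is at most $\e A_i(t,z_0)^{p_i}$.

Otherwise we apply (F1) to $w$ and a competing subspace $w'$. At $(t,z_0)$ this gives
$$
A_i^2\le D^2A_2\quad\text{if }i=1,3,\qquad\qquad A_2^2\le D^2\max(1,A_1A_3)\quad\text{if }i=2 .
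$$
Since $4/5\le p_2\le1$, we have $A_2^{3/4}\le\Phi_t^{15/16}$ and $\max(1,A_1A_3)^{p_2/2}\le\Phi_t^{2/3}$. So in this case $A_i(t+L,z)^{p_i}\le D^3\Phi_t(z_0)^{15/16}$ on $S$.

Summing over $i$, we find
$$
\frac1{|S|}\int_S\Phi_{t+L}\le1+\e\Phi_t(z_0)+3D^3\Phi_t(z_0)^{15/16}\le2\e\Phi_t(z_0)+C_\e .
$$
By \eqref{eq:compare}, $\Phi_t(z_0)\le C_0\Phi_t(z)$ on $S$, where $C_0$ does not depend on $\e$. Take $\e=1/(4C_0)$ and sum over $S$. This gives $\int\Phi_{t+L}\le\frac12\int\Phi_t+C$ for $t\ge t_0$. Since $\Phi_t$ is bounded for $t\le t_0+L$, the proposition follows.
\end{proof}

\subsection{Planes in the saddle case}
For the rest of Section \ref{sec:prelim} we are in the saddle case. Identify $\Ext^4\R^4$ with $\R$. To $w\in\Ext^2\R^4$ we attach the functions
$$
\varphi(z)=w\wedge r\wedge r_x,\qquad \psi(z)=w\wedge r\wedge r_y .
$$
Their derivatives of any fixed order are $O(|w|)$. By \eqref{eq:structure},
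\begin{equation}\label{eq:transport}
\varphi_x=\beta_0\varphi+\beta\psi,\qquad \psi_y=\gamma\varphi+\gamma_0\psi .
\end{equation}

\begin{lem}\label{lem:coordinates}
For all $t\ge0$ and $z\in\Omega$,
\begin{equation}\label{eq:norm}
\|w\|_{t,z}\asymp2^t\big(|\varphi|+|\psi|\big)+\big(|\varphi_y|+|\psi_x|\big)+2^{-t}\big(|\varphi_{yy}|+|\psi_{xx}|\big).
\end{equation}
Moreover,
\begin{equation}\label{eq:cubic}
\psi_{xxx}=\beta\varphi_{yy}+O\big(|\psi_{xx}|+|\varphi_y|+|\psi_x|+|\varphi|+|\psi|\big).
\end{equation}
\end{lem}

\begin{proof}
Write $F(z)^{-1}w=\sum_{i<j}c_{ij}\,e_i\wedge e_j$, and put $\sigma_+=|c_{13}|+|c_{23}|$ and $\sigma_0=|c_{03}|+|c_{12}|$. Then
$$
\|w\|_{t,z}\asymp2^t\sigma_++\sigma_0+2^{-t}(|c_{01}|+|c_{02}|).
$$
The Leibniz rule and \eqref{eq:structure} give
\begin{align*}
\varphi&=c_{23}, & \varphi_y&=\omega c_{12}-c_{03}+O(\sigma_+), & \varphi_{yy}&=2\omega c_{01}+O(\sigma_0+\sigma_+),\\
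\psi&=-c_{13}, & \psi_x&=\omega c_{12}+c_{03}+O(\sigma_+), & \psi_{xx}&=-2\omega c_{02}+O(\sigma_0+\sigma_+).
\end{align*}
This triangular system implies \eqref{eq:norm}. Next,
$$
\psi_{xxx}=w\wedge\big(r_{xxx}\wedge r_y+3r_{xx}\wedge r_{xy}+3r_x\wedge r_{xxy}+r\wedge r_{xxxy}\big).
$$
The $m$-component of $r_{xxx}$ is $\beta\omega$. So the coefficient of $r_y\wedge m$ in the bracket is $-\beta\omega+3\beta\omega$. Therefore $\psi_{xxx}=2\beta\omega c_{01}+O(|c_{02}|+\sigma_0+\sigma_+)$, which gives \eqref{eq:cubic}.
\end{proof}

Lemma \ref{lem:contract} does not cover planes with exponent $1$. The next lemma is the substitute.

\begin{lem}\label{lem:neutral}
Let $S$ be a square of generation $s$, let $t\ge s$, and put $T=2^{t-s}$. Let $w\in\Ext^2\R^4$ satisfy $\|w\|_{s,z}\asymp M^{-1}$ on $S$. Then
\begin{equation}\label{eq:neutral}
\int_S\|w\|_{t,z}^{-1}\,dz\ll M|S|,\qquad\quad |\{z\in S:\|w\|_{t,z}\le1\}|\ll(M/T)^{1/2}|S| .
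\end{equation}
More precisely, fix $c>0$ and let $S'$ be the set of points of $S$ where $2^s|\varphi|+|\varphi_y|+2^{-s}|\varphi_{yy}|\ge c/M$. Then for each $x$,
\begin{equation}\label{eq:fibre}
\int_{\{y:\,(x,y)\in S'\}}\|w\|_{t,(x,y)}^{-1}\,dy\ll_c2^{-s}M .
\end{equation}
\end{lem}

\begin{proof}
Fix $x$, and let $y_0$ be the least ordinate in $S$. Put $g(\eta)=M2^s\varphi(x,y_0+2^{-s}\eta)$ for $0\le\eta\le1$. By \eqref{eq:norm} and \eqref{eq:compare}, $g$ and its first three derivatives are $O(1)$. Also
$$
M\|w\|_{t,z}\gg T|g|+|g'|+T^{-1}|g''|=:W(\eta).
$$
The set $S'$ corresponds to $\{|g|+|g'|+|g''|\ge c\}$. This set is covered by $O_c(1)$ intervals, on each of which one of $|g|,|g'|,|g''|$ is at least $c/6$ throughout. Let $I$ be such an interval. To prove \eqref{eq:fibre} we show that $\int_IW^{-1}\ll1$.

This is clear unless the large function on $I$ is $|g''|$. In that case $g'$ is monotone on $I$. The set where $|g'|\le1/T$ has measure $O(1/T)$, and $W^{-1}\ll T$ there. For $\sigma=2^j/T$ with $j\ge0$, the set where $\sigma<|g'|\le2\sigma$ consists of at most two intervals of length $O(\sigma)$. On each of them $g$ is monotone and ranges over an interval of length $O(\sigma^2)$. Substituting $v=g(\eta)$, we see that their contribution is
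$$
\ll\frac1\sigma\int_0^{C\sigma^2}\frac{dv}{Tv+\sigma}\ll\frac{\log(2+T\sigma)}{T\sigma}\ll\frac{j+1}{2^j}.
$$
The sum over $j$ converges, and \eqref{eq:fibre} follows.

If $\|w\|_{t,z}\le1$, then $|g|\ll M/T$. By (F3) this holds on a subset of $I$ of measure $O((M/T)^{1/2})$. Integrating over $x$, we obtain both bounds in \eqref{eq:neutral} for the part $S'$ of $S$. The same argument applies with $(x,\varphi)$ and $(y,\psi)$ interchanged. By \eqref{eq:norm}, the two parts cover $S$ if $c$ is small.
\end{proof}

\subsection{Close contact with an asymptotic curve is rare}
The next proposition is where the bending of the asymptotic curves enters.

\begin{prop}\label{prop:rare}
Assume \eqref{eq:sublevel}, and put $c_2=\min(c_1/4,1/54)$. Fix $C\ge1$. For $1\le R\le2^s$, let $\mathcal X$ be the set of $z\in\Omega$ for which some $w\in\Ext^2\Z^4$ satisfies
\begin{equation}\label{eq:contact}
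C^{-1}R^{-1/6}\le\|w\|_{s,z}\le C,\qquad |\varphi_{yy}(z)|\ge C^{-1}2^s\|w\|_{s,z},\qquad 2^s|\psi(z)|\le\frac CR .
\end{equation}
Then $|\mathcal X|\ll_CR^{-c_2}$.
\end{prop}

\begin{proof}
We may assume that $R$, and hence $s$, is large. We discard the points where $|\beta|<R^{-1/4}$ and the points within $R^{-1/2}$ of the boundary of $\Omega$. They have measure $O(R^{-c_2})$. We then fix $y$ and work on a horizontal line.

\smallskip
\emph{Step 1: an interval attached to each point.}
Let $z_0=(x_0,y)$ be a remaining point, let $w$ satisfy \eqref{eq:contact} at $z_0$, and put $\mu=\|w\|_{s,z_0}$. We shall find an interval $J$ centred at $x_0$, whose concentric fivefold dilate $5J$ lies in $[0,1]$, such that
\begin{gather}
\|w\|_{s,(x,y)}\le C'\quad\text{for all }x\in J,\label{eq:J1}\\
|\{x\in5J:\ 2^s|\psi(x,y)|\le C/R\}|\ll R^{-1/6}|J| .\label{eq:J2}
\end{gather}
Here $C'$ depends only on $C$ and the patch.

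Let $P(h)=\sum_{j=0}^5\pi_jh^j$ be the Taylor polynomial of $h\mapsto2^s\psi(x_0+h,y)$. Put
$$
\ell=\min_{1\le j\le5}\big(\mu/|\pi_j|\big)^{1/j},\qquad J=[x_0-\ell,x_0+\ell].
$$
By \eqref{eq:norm} we have $\pi_0\ll\mu$ and $\pi_1\ll2^s\mu$. Since $|w|\ll2^s\mu$, we also have $\pi_j\ll4^s\mu$ for all $j$. Hence $\ell\gg2^{-s}$.

In the other direction, $|\beta(z_0)|\ge2^{-s/4}$, so $|\beta\varphi_{yy}|\gg2^{3s/4}\mu$ at $z_0$. The last four error terms in \eqref{eq:cubic} are $O(\mu)$. Therefore $|\psi_{xx}|+|\psi_{xxx}|\gg2^{3s/4}\mu$ at $z_0$. This means that $\max(|\pi_2|,|\pi_3|)\gg2^{7s/4}\mu$, and so
$$
2^{-s}\ll\ell\ll2^{-7s/12}.
$$
In particular $5J\subset[0,1]$. For $|h|\le5\ell$ the Taylor remainder is $O(4^s\mu\ell^6)=O(2^{-3s/2}\mu)$, and its derivative is $O(4^s\mu\ell^5)=O(\mu/\ell)$.

The set in \eqref{eq:J2} is thus contained in a set of the form $\{x_0+h:|P(h)|\ll1/R\}$. The polynomial $\eta\mapsto P(\ell\eta)$ has a coefficient of modulus $\mu\gg R^{-1/6}$. So (F3) gives \eqref{eq:J2}.

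All coefficients of $P(\ell\eta)$ are $O(\mu)$. Hence on $J$ we have $2^s|\psi|\ll\mu$ and $|\psi_x|\ll2^{-s}\mu/\ell\ll\mu$. The first equation in \eqref{eq:transport} and Gronwall's inequality now give $2^s|\varphi|\ll\mu$ on $J$. Differentiating that equation in $y$ and using the second one, we get
$$
(\varphi_y)_x=\beta_0\varphi_y+O(|\varphi|+|\psi|).
$$
So $|\varphi_y|\ll\mu$ on $J$ as well. Finally $2^{-s}(|\varphi_{yy}|+|\psi_{xx}|)\ll2^{-s}|w|\ll\mu$. By \eqref{eq:norm} this proves \eqref{eq:J1}.

\smallskip
\emph{Step 2: summation over $w$.}
Let $\mathcal B_y=\{x\in[0,1]:\Phi_s(x,y)>R^{1/54}\}$. We discard every $x_0$ that lies in an interval more than half of which belongs to $\mathcal B_y$. By the Hardy--Littlewood maximal inequality these points have measure $O(|\mathcal B_y|)$. By Proposition \ref{prop:moments}, $\int_0^1|\mathcal B_y|\,dy\ll R^{-1/54}$.

For $w\in\Ext^2\Z^4$, let $\mathcal X_w$ be the set of remaining $x_0$ at which $w$ satisfies \eqref{eq:contact}. By the Vitali covering lemma there is a disjoint family of the intervals $J$ from Step 1 whose dilates $5J$ cover $\mathcal X_w$. At least half of each $J$ lies outside $\mathcal B_y$. Using \eqref{eq:J2} and then \eqref{eq:J1}, we obtain
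$$
|\mathcal X_w|\ll R^{-1/6}\sum_J|J|\le2R^{-1/6}\big|\{x\in[0,1]\setminus\mathcal B_y:\ \|w\|_{s,(x,y)}\le C'\}\big| .
$$
By (F2), every nonzero $w\in\Ext^2\Z^4$ has $\|w\|_{s,z}\gg A_1(s,z)^{-2}$. Since $\Ext^2\Z^4$ has rank $6$, the number of $w$ with $\|w\|_{s,z}\le C'$ is $\ll(1+A_1^2)^6\ll\Phi_s(z)^8$. Therefore
$$
\sum_w|\mathcal X_w|\ll R^{-1/6+8/54}=R^{-1/54}.
$$
Integration over $y$ completes the proof.
\end{proof}

\section{Proofs of Theorems \ref{thm:RS} and \ref{thm:surface}}\label{sec:proof}

We first reduce Theorem \ref{thm:surface} to a bound for the mean of $A_2$. For $\delta>1$ the trivial bound $\mathcal N(Q,\delta)\ll\delta Q^3$ suffices. Since $\mathcal N$ is increasing in $\delta$, we may assume that $1/Q\le\delta\le1$. Let $\mathcal N_\Omega(Q,\delta)$ be the contribution of the patch fixed in Section \ref{sec:tree}.

\begin{lem}\label{lem:reduce}
Let $t\ge0$ be the integer with $2^{-t}\le\sqrt{\delta/Q}<2^{1-t}$. Then
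$$
\mathcal N_\Omega(Q,\delta)\ll\delta Q^3+Q^2\int_\Omega A_2(t,z)\,dz .
$$
\end{lem}

\begin{proof}
Put $\lambda=\sqrt{\delta Q}\ge1$. Each vector counted has the form $v=q\,r(z')+O(\delta)\,m(z')$ with $z'\in\Omega$. Thus $\|v\|_{t,z'}\ll2^{-t}Q+2^t\delta\ll\lambda$. By \eqref{eq:compare}, $\|v\|_{t,z}\le C\lambda$ on a whole square of generation $t$. Hence
$$
\mathcal N_\Omega(Q,\delta)\le4^t\int_\Omega\#\{v\in\Z^4:\|v\|_{t,z}\le C\lambda\}\,dz .
$$
Let $\lambda_i$ be the successive minima of $g_t(z)\Z^4$. By (F2) the integrand is $\ll\prod_i(1+\lambda/\lambda_i)$. Hadamard's inequality gives $(\lambda_1\cdots\lambda_i)^{-1}\le A_i$ for $i\le3$, and $\lambda_1\cdots\lambda_4\ge1$. So the integrand is
$$
\ll\lambda^4+\lambda^3A_3+\lambda^2A_2+\lambda A_1 .
$$
The means of $A_1$ and $A_3$ are bounded by Proposition \ref{prop:moments}. It remains to note that $4^t\lambda^4\asymp\delta Q^3$ and $4^t\lambda^2\asymp Q^2$.
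\end{proof}

In the convex case $p_2=1$, so Proposition \ref{prop:moments} and Lemma \ref{lem:reduce} give \eqref{eq:nolog}. Since $t\ll\log Q$, the rest of Theorem \ref{thm:surface} follows from the next statement.

\begin{prop}\label{prop:planes}
In the saddle case, $\int_\Omega A_2(t,z)\,dz\ll1+t$. If \eqref{eq:sublevel} holds, then $\int_\Omega A_2(t,z)\,dz\ll1$.
\end{prop}

\subsection{Proof of the bound with a logarithm}
Put $B_s(z)=\max\big(1,A_1(s,z)A_3(s,z)\big)$. Then $B_s^{3/4}\le\Phi_s$, so
\begin{equation}\label{eq:B}
\int_\Omega B_s^{3/4}\,dz\ll1 .
\end{equation}
By (F1), two distinct rational planes satisfy
\begin{equation}\label{eq:repel}
\|w\|_{s,z}\,\|w'\|_{s,z}\ge B_s(z)^{-1}.
\end{equation}
Call a rational plane $w$ \emph{isolated} at $(s,z)$ if $\|w\|_{s,z}^2<1/(K_0B_s(z))$. By \eqref{eq:compare} and \eqref{eq:repel}, we can fix $K_0\ge1$ so large that, for each square $S$ of generation $s$, at most one plane is isolated at $(s,z)$ for some $z\in S$.

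Let $\mathcal S_s$ be the family of squares $S$ of generation $s$ with the following property: there are $z\in S$ and a plane $w$ that is isolated at $(s,z)$ but, if $s\ge1$, is not isolated at $(s-1,z)$. This plane is unique, and we denote it by $w_S$. Put $M_S=\max_SB_s^{1/2}$. Then
\begin{equation}\label{eq:MS}
\|w_S\|_{s,z}^{-1}\asymp B_s(z)^{1/2}\asymp M_S\qquad(z\in S).
\end{equation}
Indeed, by \eqref{eq:compare} it is enough to check this at the point $z$ in the definition. Isolation at $(s,z)$ gives $\|w_S\|_{s,z}\ll B_s^{-1/2}$. The reverse bound follows from the failure of isolation at $(s-1,z)$. For $s=0$ it follows from $\|w_S\|_{0,z}\gg1$.

Now fix $t$ and $z$, and let $w$ attain $A_2(t,z)$. If $w$ is not isolated at $(t,z)$, then $A_2(t,z)\ll B_t(z)^{1/2}$. If it is, then $\|w\|_{t,z}\le1$. In that case let $s$ be the least integer such that $w$ is isolated at $(s',z)$ for all $s\le s'\le t$. Then $z$ lies in a square $S\in\mathcal S_s$ with $w_S=w$. Together with \eqref{eq:B}, this gives
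\begin{equation}\label{eq:decomp}
\int_\Omega A_2(t,z)\,dz\ll1+\sum_{s=0}^tI_s,\qquad I_s=\sum_{S\in\mathcal S_s}\int_S\|w_S\|_{t,z}^{-1}\,\mathbf 1\{\|w_S\|_{t,z}\le1\}\,dz .
\end{equation}
By \eqref{eq:neutral}, \eqref{eq:MS} and \eqref{eq:B},
\begin{equation}\label{eq:Is}
I_s\ll\sum_{S\in\mathcal S_s}M_S|S|\ll\int_\Omega B_s^{1/2}\,dz\ll1 .
\end{equation}
This proves the first assertion of Proposition \ref{prop:planes}.

\subsection{Proof of the bound without a logarithm}
Assume \eqref{eq:sublevel}. Put $\kappa=c_2/2\le1/108$ and $R=2^{\min(s,t-s)}$. We shall prove that
\begin{equation}\label{eq:goal}
I_s\ll R^{-\kappa/2}.
\end{equation}
The sum of the right side over $0\le s\le t$ is bounded. So \eqref{eq:goal} and \eqref{eq:decomp} will give the second assertion. By \eqref{eq:Is} we may assume that $R$ is large. We split the pairs $(S,z)$ in $I_s$ into three classes.

\smallskip
\emph{(I) $M_S>R^\kappa$.} By \eqref{eq:neutral} and \eqref{eq:B}, the contribution is
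$$
\ll\sum_{S:\,M_S>R^\kappa}M_S|S|\ll R^{-\kappa/2}\int_\Omega B_s^{3/4}\,dz\ll R^{-\kappa/2}.
$$

\emph{(II) $M_S\le R^\kappa$ and $R^{-2\kappa}\le\|w_S\|_{t,z}\le1$.} We use the second bound in \eqref{eq:neutral}, with $T\ge R$. The contribution is $\ll R^{2\kappa}(R^{\kappa-1})^{1/2}\le R^{-\kappa/2}$.

\smallskip
\emph{(III) $M_S\le R^\kappa$ and $\|w_S\|_{t,z}<R^{-2\kappa}$.} Let $\varphi,\psi$ be the functions attached to $w_S$. At such a point $z$, formula \eqref{eq:norm} at generation $t$ gives
\begin{equation}\label{eq:small}
2^s(|\varphi|+|\psi|)\ll R^{-1},\qquad |\varphi_y|+|\psi_x|\ll R^{-2\kappa}.
\end{equation}
Both quantities are much smaller than $\|w_S\|_{s,z}\asymp M_S^{-1}\ge R^{-\kappa}$. So \eqref{eq:norm} at generation $s$ forces $|\varphi_{yy}|+|\psi_{xx}|\gg2^s/M_S$. The setting is symmetric in $x$ and $y$. It therefore suffices to treat the set $\mathcal E$ of points of class (III) at which $|\varphi_{yy}|\ge|\psi_{xx}|$. On this set
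\begin{equation}\label{eq:dominant}
|\varphi_{yy}|\gg2^s/M_S .
\end{equation}

Each square $S$ is a union of vertical segments of length $2^{-s}$. Let $\mathcal E^*$ be the union of those segments that meet $\mathcal E$; boundaries of squares have measure zero and are ignored. By \eqref{eq:dominant} we may apply \eqref{eq:fibre} on each segment. So the contribution of $\mathcal E$ to $I_s$ is
\begin{equation}\label{eq:Estar}
\ll R^\kappa|\mathcal E^*| .
\end{equation}

We claim that $w_S$ satisfies \eqref{eq:contact}, for a suitable constant $C$, at every point of $\mathcal E^*\cap S$.

The first condition follows from \eqref{eq:MS} and $1\le M_S\le R^{1/6}$.

For the second, note that $|\varphi_{yyy}|\ll|w_S|\ll2^s/M_S$. So $\varphi_{yy}$ changes by $O(1/M_S)$ along a segment. Since $2^s\ge R$ is large, \eqref{eq:dominant} persists on the whole segment.

For the third, \eqref{eq:transport} and \eqref{eq:norm} give $|\psi_y|\ll|\varphi|+|\psi|\ll2^{-s}$ on $S$. So $2^s\psi$ changes by $O(2^{-s})=O(1/R)$ along a segment, and the bound for $\psi$ in \eqref{eq:small} persists. This proves the claim.

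Proposition \ref{prop:rare} now gives $|\mathcal E^*|\ll R^{-2\kappa}$. By \eqref{eq:Estar}, class (III) contributes $O(R^{-\kappa})$. This proves \eqref{eq:goal}, and with it Proposition \ref{prop:planes} and Theorem \ref{thm:surface}. \qed

\subsection{Proof of Theorem \ref{thm:RS}}
Let $\alpha\notin\{0,1,2\}$, and put
$$
f(X,Y)=(X^\alpha+Y^\alpha-1)^{1/\alpha},\qquad U=\{X,Y>0:\ X^\alpha+Y^\alpha>1\}.
$$
This function is analytic. Its graph is the slice $X_4=1$ of the cone $\sum_i\epsilon_iX_i^\alpha=0$, $X_i>0$, where $\epsilon=(1,1,-1,-1)$. Fix a point of the graph and put $\nu_i=\epsilon_iX_i^\alpha$, so that $\sum_i\nu_i=0$. For $\xi\in\R^4$ and small $\tau$,
\begin{equation}\label{eq:series}
\sum_i\epsilon_i\big(X_i(1+\tau\xi_i)\big)^\alpha=\sum_{j\ge1}\binom\alpha j\tau^j\sum_i\nu_i\xi_i^j .
\end{equation}

\emph{Curvature.} The form $\sum_i\nu_i\xi_i^2$ has signature $(2,2)$, and $\mathbf 1=(1,1,1,1)$ is isotropic for it. The tangent plane of the graph is given by $\sum_i\nu_i\xi_i=0$ and $\xi_4=0$. It is thus a complement of $\R\mathbf 1$ in the orthogonal space of $\mathbf 1$, and the form has signature $(1,1)$ on it. Since $\binom\alpha2\ne0$, \eqref{eq:series} shows that this restriction is a nonzero multiple of the second fundamental form. Hence $\det\operatorname{Hess}f<0$.

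\emph{Lines.} Suppose that a segment through our point lies on the graph. Then \eqref{eq:series} vanishes identically for some $\xi\neq0$ with $\xi_4=0$. Because $\alpha\notin\{0,1,2\}$, this gives
$$
\sum_i\nu_i\xi_i^j=0\qquad(j=0,1,2,3).
$$
Group the indices according to the value of $\xi_i$. By the Vandermonde determinant, the $\nu_i$ sum to zero over each group. No group is a singleton, and there is more than one group. So the groups are $\{1,3\},\{2,4\}$ or $\{1,4\},\{2,3\}$. This means that $Y=1$ or $X=1$. The graph is therefore nowhere ruled, and \eqref{eq:nolog} applies to $f$.

\emph{Counting.} Put $D=2^{|\alpha|}$. If $\delta>1/(2D^2)$, the trivial bound $E_\alpha(N,\delta)\le N^4$ suffices. Otherwise take a solution of \eqref{eq:ineq}, and put $q=n_4$, $X=n_1/q$ and $Y=n_2/q$. Then
$$
\big|X^\alpha+Y^\alpha-1-(n_3/q)^\alpha\big|\le D\delta,\qquad D^{-1}\le(n_3/q)^\alpha\le D .
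$$
So $(X,Y)$ lies in the compact set
$$
K=\big\{(X,Y)\in[\tfrac12,2]^2:\ (2D)^{-1}\le X^\alpha+Y^\alpha-1\le2D\big\}\subset U .
$$
By the mean value theorem, $|qf(X,Y)-n_3|\le C_\alpha\delta N$. Theorem \ref{thm:surface} now gives
$$
E_\alpha(N,\delta)\le\mathcal N(2N,C_\alpha\delta N)\ll_\alpha\delta N^4+N^2 .
$$
Together with \eqref{eq:lower}, this proves Theorem \ref{thm:RS}. \qed

\end{document}
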